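\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\def\EE{{\mathbb E}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\DD{{\mathbb D}}
\def\Bo{{\mathcal B}}
\def\KK{{\mathcal K}}
\def\a{\alpha}
\def\b{\beta}
\def\z{\zeta}
\def\L{\Lambda}
\def\eps{\varepsilon}
\def\dd{{\,\mathrm d}}
\def\O{{\mathrm O}}
\def\oo{\infty}
\def\bc{\beta_{\mathrm c}}
\def\zc{\zeta_{\mathrm c}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}
\title{Sharp Borel type bounds and divergence of the $1/d$ expansion
for the self-avoiding walk connective constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine the large order behaviour of the $1/(2d)$ expansion of
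$\bc$, the reciprocal of the connective constant of $\ZZ^d$. To leading order,
the coefficients are those of the spherical model. In particular, the series
diverges and changes sign infinitely often. We obtain the optimal form of
Graham's Borel type bounds. We also show that the Borel transform continues
analytically along the whole positive axis, and that its truncated Laplace
transforms recover $\bc$ beyond every exponential order in $d$.
\end{abstract}

\section{Introduction}
Write $c_n$ for the number of $n$-step nearest neighbour paths in $\ZZ^d$ that
start at the origin and visit no site twice. The connective constant is
$\mu=\lim c_n^{1/n}$. Put $\bc=1/\mu$ and $s=1/(2d)$. Fisher and Gaunt
\cite{FG} computed the first terms of an expansion of $\mu$ for large $d$, and
Kesten \cite{Kesten} proved that $\mu=2d-1-s+\O(s^2)$. Hara and Slade \cite{HS}
used the lace expansion to obtain an asymptotic series to all orders,
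\[
\bc(s)\sim\sum_{n=1}^\oo\a_ns^n=s+s^2+2s^3+6s^4+27s^5+\dots
\]
Thirteen coefficients were computed in \cite{CLS}; the last two are negative.

The closest earlier work is that of Graham \cite{Graham}, who proved that the
remainder after $M-1$ terms is at most $C^Ms^MM!$ for an unspecified constant
$C$. To our knowledge this has not been improved, and the long-standing
conjecture that the series diverges has remained open; see \cite{Kawamoto} for
a recent account. We settle that conjecture and find the exact size of the
remainder.

Let $I_n$ be the modified Bessel functions and let $g(x)=x-\log I_0(x)$. We will
see that $I_0(x)=I_1(x)$ has exactly one solution $x_*$ with $0<\im x<5$, and
that
\[
x_*\approx1.28+2.98i,\qquad t_*:=g(x_*)\approx1.524+0.549i.
\]
Set $r=|t_*|\approx1.620$, $R=r/2\approx0.810$ and
$\psi=\arg t_*\approx0.346$.

\begin{thm}\label{bound}
There is a constant $C_1$ such that for all $d\ge1$ and $M\ge1$,
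\[
\left|\bc(s)-\sum_{n=1}^{M-1}\a_ns^n\right|\le C_1\,M!\,M^{-3/2}(s/R)^M.
\]
\end{thm}

\begin{thm}\label{order}
There are constants $A>0$ and $\psi_0$ such that, as $n\to\oo$,
\[
\a_n=n!\,n^{-3/2}R^{-n}\big(A\cos(n\psi+\psi_0)+\O(1/n)\big).
\]
Moreover $\a_n=2^{n-1}n!\,a_n+\O(n!\,n^{-5/2}R^{-n})$, where
$g^{-1}(t)=\sum a_nt^n$.
\end{thm}

\noindent So the radius of convergence is zero, and the sign changes once every
$\pi/\psi\approx9.08$ terms on average. Letting $s\to0$ shows that neither $R$
nor the exponent $3/2$ in Theorem~\ref{bound} can be improved.

Section~\ref{sec:borel} contains a third theorem, on Borel summation, and the
facts that we need about $g$. In Section~\ref{sec:exp} we expand the equation
for $\bc$ into diagrams. Their Borel transforms are summed near the positive
axis in Section~\ref{sec:fac}, and in the disc of radius $r$ in
Section~\ref{sec:diag}. The theorems are proved in Sections~\ref{sec:sum}
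and~\ref{sec:proof}.

\section{Borel summation and the spherical model\label{sec:borel}}
Let $B(t)=\sum\a_nt^n/n!$. Motivated by Sokal's criterion \cite{Sokal}, Graham
conjectured that $B$ continues analytically along the positive axis and that
$\bc=s^{-1}\int_0^\oo e^{-t/s}B(t)\dd t$. We prove the first assertion, and the
second up to an error smaller than every exponential.

\begin{thm}\label{borel}
The function $B$ extends analytically to a neighbourhood of $[0,\oo)$. For
every $T>0$ there is a constant $C_T$ such that for all $d\ge1$,
\[
\left|\bc(s)-\frac1s\int_0^Te^{-t/s}B(t)\dd t\right|\le C_Te^{-T/s}.
\]
\end{thm}

\noindent This falls short of the full conjecture. We have no exponential bound
on $B$ at infinity, so the convergence of the untruncated integral, and its
exact equality with $\bc$, remain open.

The numbers $2^{n-1}n!\,a_n$ in Theorem~\ref{order} are the coefficients of
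$s^n$ for the critical point $\frac12\int_0^\oo e^{-dg(x)}\dd x$ of the
spherical model. The divergence and oscillation of that series are due to
Gerber and Fisher \cite{GF}, and the analogy with the self-avoiding walk is
discussed in \cite{CLS,Graham}. The solutions of $I_0=I_1$ are tabulated, in a
rotated form, in \cite{Mac}. We prove the facts that we use.

Write $h=g^{-1}$, $p_n=I_n/I_0$ and $\DD_u=\{|t|<u\}$.

\begin{lem}\label{h}
The function $h$ is analytic in $\DD_r$ and continuous on its closure. Its only
singularities on $|t|=r$ are square root branch points at $t_*$ and $\bar t_*$,
with $h(t_*)=x_*$. The function $g$ is analytic near the closure of
$U=h(\DD_r)$. If $x\in\bar U$ and $\re x\le0$, then $|x|\le r$.
\end{lem}
\begin{proof}
Write $x=a+ib$, and let $j_1\approx2.40$, $j_2\approx5.52,\dots$ be the
positive zeros of $J_0$. Then
\[
g'=1-p_1,\qquad p_1'=1-\frac{p_1}x-p_1^2,\qquad
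p_1=\sum_k\Big(\frac1{x-ij_k}+\frac1{x+ij_k}\Big).
\]
Thus $\re p_1$ has the sign of $a$. The function $g$ is analytic on
$V=\{a>0\}\cup\DD_2$. Its critical points have $a>0$, and $g''=1/x\ne0$ at each
of them. If $a\le0$ and $|x|\le2$, then $\re(g(x)/x)\ge1$, so $|g(x)|\ge|x|$.

\emph{Critical points.} If $a,b>0$ and $p_1$ is real, then
$\im p_1'=bp_1/|x|^2>0$. So for fixed $b>0$, $\im p_1$ has at most one zero in
$a>0$, where it crosses upwards. It is positive for large $a$. At $a=0$ it
equals $J_1(b)/J_0(b)$, which for $0<b<j_2$ is negative on a single interval.
The points with $a>0$, $0<b<j_2$ and $p_1$ real therefore form a single arc.
Along it $p_1$ is strictly monotone, because $p_1'\ne0$. Hence there is at most
one critical point with $0<b<j_2$. There is none on the real axis.

Let $\phi(x)=e^{-g(x)}=\EE e^{-x(1-\cos q)}$, with $q$ a uniform angle. At a
critical point the Wronskian identity $I_0K_1+I_1K_0=1/x$ gives
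\[
\frac1{\phi(x)}=xe^x\big(K_0(x)+K_1(x)\big)
=x^{1/2}\int_0^\oo e^{-v}v^{-1/2}\sqrt{2+v/x}\dd v.
\]
The square root has real part at least $\sqrt2$, so
\be\label{wronskian}
|x|\le e^{2\re g(x)}/(2\pi).
\ee

\emph{Location of $x_*$.} Let $x_0=1.28+2.98i$. The power series of $I_0$ and
$I_1$ give $|\phi'(x_0)|<10^{-4}$, $|\phi''(x_0)|>0.06$, $\phi''(1.27)<0.21$
and, to three decimals,
\[
\begin{array}{c|ccccc}
b&0&1&2&2.5&2.98\\\hline
\re g(1.28+ib)&0.906&1.048&1.383&1.498&1.524\\
\im g(1.28+ib)&0&0.426&0.608&0.576&0.549
\end{array}
\]
For $a\ge1.27$ we have $|\phi''|<0.21$ and $|\phi'''|<0.42$. By Rouch\'e's
theorem there is a critical point $x_*$ within $0.01$ of $x_0$. Also
$|g-g(x_0)|<10^{-3}$ on $[x_0,x_*]$, so $1.61<r<1.63$. On each interval of the
table, $\phi$ differs from its linear interpolant by at most $0.21/8$ times the
squared length. For $b\le2$ this gives $|g|<1.52+0.12$, and for $b\ge2$ it
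gives $|g|<1.65+0.04$. So $|g|<1.7$ on the polygonal path $0,1.28,x_0,x_*$.

\emph{The disc of convergence.} Let $r'$ be the radius of convergence of $h$.
If $r'\ge1.7$, then $h(g(x))=x$ all along this path, which is impossible at
$x_*$. So $r'<1.7$.

Suppose that $h$ leaves $V$, and take $t$ of least modulus with
$h(t)\in\partial V$. As $|t|<2$, we must have $h(t)=ib$ with $|b|>2$. Then
$\re h$ has a local minimum at $t$ relative to $\bar\DD_{|t|}$. Hence
$th'(t)=t/g'(ib)$ is real and non-positive. This contradicts $\re g'(ib)=1$ and
$\re t=-\log|J_0(b)|>0$. So $h(\DD_{r'})\subset V$.

Since $\phi\to0$ at infinity in $V$, $h$ is bounded. Its cluster set at a
boundary point $t$ is a connected subset of the discrete set
$\phi^{-1}(e^{-t})$. Thus $h$ extends continuously, and it extends analytically
unless $h(t)$ is a critical point. The previous paragraph now applies on
$|t|=r'$ too. By \eqref{wronskian}, a critical point in $h(\bar\DD_{r'})$ has
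modulus less than $5$, so it is $x_*$ or $\bar x_*$. There must be a
singularity on the circle of convergence, so $r'=r$.
\end{proof}

\begin{lem}\label{pn}
Let $\rho(u)=1-\sqrt{1-u}$. For $n\ge1$ and $|t|\le u$,
\[
|p_n(h(t))|\le\rho(u)^n\quad\text{if }u\le1,\qquad
|p_n(h(t))|\le u^{2.7}\quad\text{if }1\le u\le r.
\]
\end{lem}
\begin{proof}
The ratios $v_n=xI_n/I_{n-1}$ tend to zero and satisfy
$v_n=x^2/(2n+v_{n+1})$. For $|x|\le2$, backward induction gives $|v_n|\le0.54$
for $n\ge4$, $|v_3|\le0.74$ and $|v_2|\le1.23$. Hence, for $n\ge2$,
\[
\Big|\frac{v_n}{v_1}\Big|=\Big|\frac{2+v_2}{2n+v_{n+1}}\Big|\le1,\qquad
\Big|1-\frac{v_2}{v_1}\Big|=\Big|\frac12+\frac{v_3/2-v_2}{4+v_3}\Big|\le1.
\]
So $|p_n|\le|p_1|^n$ and $|p_1^2-p_2|\le|p_1|^2$. Let $x=h(t)$ and use
$p_1'=(1+p_2)/2-p_1^2$. As long as $|x|\le2$ and $|p_1|<1$,
\[
\Big|\frac{\dd p_1}{\dd t}\Big|
=\Big|\frac{1+p_1}2-\frac{p_1^2-p_2}{2(1-p_1)}\Big|\le\frac1{2(1-|p_1|)},
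\qquad\Big|\frac{\dd x}{\dd t}\Big|\le\frac1{1-|p_1|}.
\]
Integrating along rays gives $|p_1|\le\rho(|t|)$ and $|x|\le2\rho(|t|)$. The
two conditions therefore persist for $|t|<1$, which proves the first bound.

Now let $x\in\bar U$. If $\re x\ge0$, Parseval's identity gives
$2|e^{-x}I_n(x)|^2\le1$, so $|p_n|\le e^r/\sqrt2<3.61$. Otherwise $|x|\le r$
and $|p_n|\le I_1(r)/J_0(r)<2.6$. As $3.61<r^{2.7}$, the second bound follows
from the three circles theorem.
\end{proof}

\section{The expansion $\L=1+\sum_m\L_m$\label{sec:exp}}
The lace expansion \cite{BS,Slade} defines $\Pi(\b)=\sum\pi_n\b^n$ by
$\sum c_n\b^n=1/(1-2d\b-\Pi(\b))$. For large $d$ the series for $\Pi$ converges
absolutely at $\bc$, and $2d\bc=1-\Pi(\bc)$ \cite[(2.2)]{HS}. It is convenient
to work with $1/(1-\Pi)$.

For a partition $P$ of $\{0,\dots,n\}$, let
$\nu(P)=\prod_{\mathsf b\in P}(-1)^{|\mathsf b|-1}(|\mathsf b|-1)!$ be its
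M\"obius function. Write $P\prec y$ if the sequence $y=(y_0,\dots,y_n)$ is
constant on each block. If $N_i=\#\{i'<i:y_{i'}=y_i\}$, then
\be\label{mobius}
\sum_{P\prec y}\nu(P)=1\{y_0,\dots,y_n\text{ are distinct}\},\qquad
\sum_{P\prec y}|\nu(P)|=\prod_i(1+N_i).
\ee
Call $i\in\{1,\dots,n\}$ a \emph{gap} of $P$ if no block meets both $[0,i-1]$
and $[i,n]$. Let $\lambda_n$ be the sum of $\nu(P)$ over $n$-step walks
$\omega$ from the origin and gapless $P\prec\omega$. Inserting \eqref{mobius}
into $c_n$ and splitting at the gaps shows that
$\sum\lambda_n\b^n=1/(1-\Pi(\b))$. We use the parametrization
\[
\b=\frac1{2(d-\z)}.
\]
The critical value is $\zc=\frac12+\O(1/d)$ by Kesten's theorem, and it
satisfies
\be\label{critical}
\sum_n\lambda_n\bc^n=1-\zc/d.
\ee

A \emph{diagram} of size $m\ge1$ is a partition of $\{0,\dots,m\}$ with no gaps
and no singletons. Let $\kappa(y_0,\dots,y_m)$ be the sum of $\nu(P)$ over
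diagrams $P\prec y$. Deleting singletons gives
$\lambda_n=\sum_{m=1}^n\lambda_{m,n}$ for $n\ge1$, where
\be\label{lambda}
\lambda_{m,n}=\sum_\omega\ \sum_{0=i_0<\dots<i_m=n}
\kappa(\omega_{i_0},\dots,\omega_{i_m}).
\ee
Every step of a contributing walk lies on a closed subwalk. So the walk uses at
most $n/2$ coordinate axes, and $\lambda_{m,n}$ is a polynomial in $d$ of
degree at most $n/2$. We may therefore define formal power series in $1/d$ by
\be\label{Lambda}
\L_m(\z)=\sum_n\lambda_{m,n}\b^n,\qquad
\L(\z)=1+\sum_m\L_m(\z)=1-\frac1{2d}-\frac{\Phi(\z)}{d^2}.
\ee
Only $\lambda_2=-2d$ contributes at order $1/d$, so $\Phi$ is also such a
series. For $f=\sum f_nd^{-n}$, let $\Bo f(t)=\sum f_nt^n/n!$. All our
estimates are uniform for complex $\z$ in bounded sets, and the domains of
analyticity in Lemmas~\ref{axis} and~\ref{disc} do not depend on $\z$.
Constants $C$ may change from line to line. They never depend on $m$, $P$
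or~$d$.

As for the spherical model, continuous time makes the coordinates independent.
Regard a diagram $P$ as a graph whose vertices are the blocks, with edge
$e\in\{1,\dots,m\}$ joining the blocks of $e-1$ and $e$. This graph is
connected and has no bridge. Let
\be\label{F}
F_P(x)=\sum_y\prod_{e=1}^mI_{y_e-y_{e-1}}(x_e)
=\EE\exp\sum_{e=1}^mx_e\cos q_e.
\ee
The sum is over integer sequences with $y_0=0$ and $P\prec y$. In the Fourier
representation on the right, $q$ is a uniform $\RR/2\pi\ZZ$-valued flow on the
graph. Each $q_e$ is uniform, as $e$ lies on a cycle.

Write $\ell=x_1+\dots+x_m$ and $g_P=\ell-\log F_P$. Jensen's inequality gives
$g_P\ge g(\ell)$ on $\RR_+^m$. Now $F_P^d$ is the generating function for walks
in $\ZZ^d$ made of $m$ pieces whose endpoints respect $P$, with weight
$(x_e/2)^{n_e}/n_e!$ for a piece of $n_e$ steps. So for $L>0$ and real $\z<d$,
\be\label{cutoff}
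\L_m^L:=\sum_P\nu(P)\int_{\ell\le L}e^{-(d-\z)\ell}\,
\partial_1\cdots\partial_mF_P^d\dd x=\sum_n\lambda_{m,n}\b^n\chi_n.
\ee
Here the integral is over $x\in\RR_+^m$, and $\chi_n$ is the probability that a
Poisson variable of mean $L(d-\z)$ is at least $n$. By Laplace's method, the
large $d$ expansion of the integral is found by expanding
$\partial_1\cdots\partial_mF_P^d$ in powers of $x$ and integrating termwise
over $\RR_+^m$. The asymptotic expansion of $\L_m^L$ is thus $\L_m$.

Let $(d)_j=d(d-1)\cdots(d-j+1)$. The chain rule gives
\[
\partial_1\cdots\partial_mF_P^d=\sum_{j=1}^m(d)_jF_P^{d-j}\Psi_{P,j},
\]
where $\Psi_{P,j}$ is a sum of products of $j$ derivatives of $F_P$. In
particular, $\Psi_{P,j}$ has non-negative Taylor coefficients. Define
$b_{m,j}(t)$ by summing over $P$, with weight $\nu(P)$, the density of the
image of the measure
\be\label{measure}
e^{\z\ell}F_P^{-j}\Psi_{P,j}\dd x
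\ee
under $g_P$. It vanishes to order at least $m-1$ at $t=0$. Watson's lemma then
gives
\be\label{BL}
\Bo\L_m(t)=\sum_{j=1}^m(\partial_t)_j\int_0^tb_{m,j}(t')\dd t'.
\ee

\section{Factorial bounds on $\L_m$\label{sec:fac}}
\begin{lem}\label{axis}
For every $T>0$ there are a convex neighbourhood $\Omega$ of $[0,T]$ and
$\delta>0$ such that $b_{m,j}$ and $\Bo\L_m$ are analytic on $\Omega$, with
\[
|b_{m,j}|\le C^m/j!,\qquad|\Bo\L_m|\le C^mm^{-\delta m}.
\]
\end{lem}
\noindent Taking absolute values diagram by diagram only gives the bound $C^m$.
The extra decay comes from cancellations between diagrams. We establish it near
the origin, and then spread it over $\Omega$.

\begin{lem}\label{small}
Let $\bar\lambda_{m,n}$ be the sum \eqref{lambda} with $|\kappa|$ in place of
$\kappa$. Then
\be\label{count}
\bar\lambda_{m,n}\le C^n(2d)^n\min\{1,\ 1/d+n/d^2\}^{m/4}.
\ee
Moreover $|\Bo\L_m|\le2m^{-m/4}$ on a disc about $0$ that does not depend
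on $m$.
\end{lem}
\begin{proof}
Use inclusion--exclusion over the set of singletons and the set of gaps. By
\eqref{mobius}, this writes $\kappa$ as a signed sum of at most $2^{2m+1}$
indicators. So $|\kappa|\le8^m$.

A walk that contributes to \eqref{lambda} returns to an earlier site at more
than $m/2$ times, of which at least $m/4$ have the same parity. Given a simple
random walk up to time $i-2$, the probability of such a return at time $i$ is
at most $1/(2d)+2n/(2d)^2$. There are at most $2^n$ choices for these times,
and at most $2^n$ for the times $i_k$. This proves \eqref{count}.

Next write $\lambda_{m,n}(d)=\sum_{k\le n/2}\binom dk\lambda^{[k]}$, where
$\lambda^{[k]}$ comes from the walks in $\ZZ^k$ that use every axis. For
complex $d$ with $|d|=n+2|\z|$, we have $|\binom dk|\le C^n\binom nk$. Applying
\eqref{count} in dimension $n$, we get $|\lambda_{m,n}(d)\b^n|\le C^nn^{-m/4}$
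on this circle. Only the terms with $m\le n\le2v$ contribute to the coefficient
of $d^{-v}$ in $\L_m$. By Cauchy's estimate, that coefficient is at most
$C^vv!\,m^{-m/4}$ in absolute value.
\end{proof}

\begin{lem}\label{Psi}
Fix $L$. For $x\in\RR_+^m$ with $\ell\le L$, we have
$\sum_P|\nu(P)|\Psi_{P,j}(x)\le C^mm!/j!$.
\end{lem}
\begin{proof}
Take $d=m$. Then $j!\,\Psi_{P,j}\le\partial_1\cdots\partial_mF_P^m$, since
$F_P\ge1$. The right side is $m^me^{m\ell}$ times the probability that
$P\prec y$, for a random sequence $y$ in $\ZZ^m$ with independent increments.
The $e$th increment is one simple random walk step followed by a Poisson number
of further steps, of mean $mx_e$. No value of an increment has probability
above $1/(2m)$. So the conditional mean of $1+N_i$ given $y_0,\dots,y_{i-1}$ is
at most $3/2$. Now apply the second identity in \eqref{mobius}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{axis}]
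Put $x=\ell\theta$, with $\theta$ in the unit simplex, which has volume
$1/(m-1)!$. By \eqref{F}, $g_P(\ell\theta)=\ell-\log\EE e^{\ell Z}$ with
$|Z|\le1$ and $\EE Z=0$. The $\ell$-derivative of this function is at least
$e^{-2\ell}$ for $\ell\ge0$. It is analytic and bounded by $2/\cos1$ in the
strip $|\im\ell|\le1$. Also $g_P\ge g(\ell)\to\oo$ for real $\ell\to\oo$.

Hence $g_P(\ell\theta)=t$ has an analytic solution $\ell(t)$ on a neighbourhood
of $[0,T]$. The neighbourhood, and a bound $L$ on $|\ell|$ and $|\ell'|$, can
be chosen independently of $P$ and $\theta$. We have
\[
b_{m,j}(t)=\sum_P\nu(P)\int\ell^{m-1}\ell'\,e^{\z\ell}e^{j(t-\ell)}
\Psi_{P,j}(\ell\theta)\dd\theta.
\]
Since $|\Psi_{P,j}(\ell\theta)|\le\Psi_{P,j}(L\theta)$, Lemma~\ref{Psi} gives
the first bound. By Cauchy's estimates, the operator $(\partial_t)_j$ costs a
factor of at most $C^jj!$ on a smaller neighbourhood. So $|\Bo\L_m|\le C^m$ by
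\eqref{BL}.

We finish with the two constants theorem \cite[Section~4.3]{Ransford}. If an
analytic function is bounded by $K$ on a domain and by $\eps\le K$ on a fixed
disc inside it, then on each compact subset it is bounded by
$K^{1-\delta}\eps^\delta$. Here $\delta>0$ depends only on the three sets.
Lemma~\ref{small} supplies $\eps=2m^{-m/4}$.
\end{proof}

\section{Diagrammatic estimates\label{sec:diag}}
We now show that the nearest singularities come from diagrams with a single
long loop.

\begin{lem}\label{disc}
The function $\Bo\L(\z)$ is analytic on $\bar\DD_r\setminus\{t_*,\bar t_*\}$.
Near $t_*$,
\[
\Bo\L(\z)(t)+e^{(\z-1/2)x_*}h'(t)
\]
is an analytic function of $\sqrt{t_*-t}$. The same holds with $\bar t_*$ and
$\bar x_*$.
\end{lem}

Say that two edges of a diagram are in the same \emph{class} if they are equal
or form an edge cut. This is an equivalence relation, and $q_e=\pm q_{e'}$
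within a class. So $F_P$ depends only on the class totals
$X_c=\sum_{e\in c}x_e$. Contract all but one edge in each class. The resulting
graph $G$ has one edge for each class, and each of its cuts has at least three
edges. By \eqref{F},
\[
Q:=\frac{F_P}{\prod_cI_0(X_c)}=\sum_n\prod_cp_{n_c}(X_c),
\]
where $n$ runs over the gradients of integer valued functions on the vertices
of~$G$.

Suppose that $|p_k(X_c)|\le\rho_c^{|k|}$ for all $k$ and $c$. For a non-empty
edge cut $E$ of $G$, put $w_E=\prod_{c\in E}\rho_c$, and let $W=\sum_Ew_E$.
Decomposing a function into its level sets writes its gradient as a sum of
oriented cuts, with no cancellation on any edge. Therefore, if $W\le0.132$,
\be\label{Q}
|Q-1|\le\prod_E\frac{1+w_E}{1-w_E}-1\le\frac{2W}{1-W},\qquad
|\log Q|\le\log\frac{1-W}{1-3W}\le2.75\,W.
\ee
The next lemma is a weighted form of Hamming's sphere packing argument.

\begin{lem}\label{cuts}
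\textup{(i)} If $\rho_c=\rho(u_c)$ with $0\le u_c\le1$ and $\sum u_c=2$, then
$W\le1/8$.

\textup{(ii)} If one edge has weight $K\ge1$, and the others have weights
$\rho(u_c)$ with $\sum u_c=v\le1$, then $W\le Kv^2/8$.
\end{lem}
\begin{proof}
(i) We may take the weights to be positive. Two distinct cuts differ in at
least three edges, because their symmetric difference is a cut. So the sets $E$
and $E\setminus\{c\}$, for $c\in E$, are all distinct and have at least two
elements. With $S=\sum\rho_c$, it follows that
\be\label{packing}
\sum_Ew_E\Big(1+\sum_{c\in E}\frac1{\rho_c}\Big)\le\prod_c(1+\rho_c)-1-S.
\ee
Note that $u_c=2\rho_c-\rho_c^2$ and $1\le S\le2$. For $0<\rho\le1$ and
$u=2\rho-\rho^2$, calculus gives
\[
\frac1\rho+5u\ge\frac{17}3,\qquad
\log(1+\rho)\le\rho\log\frac43+u\log\frac32.
\]
(The minimum in the first is $5.698\dots$, near $\rho=0.413$. In the second,
the right side minus the left vanishes at $0$ and $1$, and its derivative is
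concave and positive at $0$.)

Apply the first inequality to three edges of $E$. This shows that the bracket
in \eqref{packing} is at least $8$. The second inequality gives
\[
\log\prod_c(1+\rho_c)\le\log3+(S-1)\log\tfrac43\le\log(2+S),
\]
so the right side of \eqref{packing} is at most $1$.

(ii) By convexity, $\rho(u_c)\le v\rho(u_c/v)$. Every cut contains at least two
edges besides the special one. Compare with (i), giving the special edge the
weight $\rho(1)=1$ and the others the weights $\rho(u_c/v)$.
\end{proof}

We change variables so that $g$ becomes linear on every class. For $\theta$ in
the unit simplex, let $\Theta_c=\sum_{e\in c}\theta_e$ and
$\Theta=\max_c\Theta_c$. Put
\be\label{change}
x_e=\theta_e\,h(\Theta_c\tau)/\Theta_c\quad(e\in c),\qquad\text{so that}\qquad
g_P=\tau-\log Q.
\ee
The Jacobian is
$\tau^{m-1}\prod_ch'(\sigma_c)\big(h(\sigma_c)/\sigma_c\big)^{|c|-1}$, where
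$\sigma_c=\Theta_c\tau$.

\begin{lem}\label{rouche}
Suppose that $\Theta<1$, and let $\tau_0=\min\{2,r/\Theta\}$. For
$|t|<r+(1-\Theta)/200$, the equation $\tau-\log Q=t$ has a unique solution
$\tau(t)\in\DD_{\tau_0}$, and it is analytic in $t$. If $\Theta>1/2$, then
$|\log Q|\le C(1-\Theta)^2$ on $\DD_{\tau_0}$.
\end{lem}
\begin{proof}
Let $|\tau|\le\tau_0$. If $\Theta\le1/2$, then $W\le1/8$ by Lemmas~\ref{pn}
and~\ref{cuts}(i). Otherwise put $u=\Theta\tau_0\in(1,r]$ and
$v=\tau_0-u\le2-u$. By Lemmas~\ref{pn} and~\ref{cuts}(ii),
\[
W\le\tfrac18u^{2.7}v^2\le\tfrac18\max_uu^{2.7}(2-u)^2<0.132.
\]
So \eqref{Q} applies in both cases, and the last claim follows.

If $\tau_0=2$, then $|\log Q|\le0.363<2-r-1/200$. If $\tau_0<2$, then $u=r$ and
$1-\Theta\le v=\tau_0-r<0.39$, so $|\log Q|\le1.3v^2\le0.51v$. In either case
$|\log Q|\le\tau_0-r-(1-\Theta)/200$, and Rouch\'e's theorem applies.
\end{proof}

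\begin{proof}[Proof of Lemma~\ref{disc}]
The diagram of size one gives
\be\label{m1}
\Bo\L_1(t)=-e^{\z h(t)}p_1(h(t))h'(t).
\ee
Every other diagram has at least two classes. Fix a small $\eps>0$. Split the
simplex into the \emph{bulk} $\Theta\le1-\eps$ and the \emph{corners}
$\Theta_c>1-\eps$. For small $t>0$ this splits $b_{m,j}(t)$ into parts, which
we continue separately.

\emph{Step 1: the bulk.} By Lemma~\ref{rouche} and the Schwarz lemma, $\tau(t)$
is analytic on $\DD_{r+\eps/400}$, and there the $\Theta_c\tau(t)$ stay in a
fixed compact subset of $\DD_r$. Thus the Jacobian is at most $C^m$, and
$|x_e|\le C\theta_e$. As in the proof of Lemma~\ref{axis}, the bulk part of
$b_{m,j}$ is analytic on this disc and bounded by $C^m/j!$.

\emph{Step 2: a corner.} Use $X=X_c$ and $v=(1-\Theta_c)\tau$ as variables,
together with the proportions $\theta_e/\Theta_c$ for $e\in c$ and
$\theta_e/(1-\Theta_c)$ for $e\notin c$. The proportions range over two
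simplices, whose product has volume at most $2^m/(m-2)!$. We have
\[
g_P=g(X)+w,\qquad w=v-\log Q.
\]
For $X$ in a fixed small neighbourhood $U'$ of $\bar U$, the $p_n(X)$ are
bounded uniformly in $n$. By Lemma~\ref{cuts}(ii), $\log Q=\O(v^2)$ uniformly
for small complex $v$. So $v$ is an analytic function of $(X,w)$ on
$U'\times\DD_{w_0}$, for an absolute constant $w_0>0$.

For fixed proportions, write the measure \eqref{measure} as
$\KK(X,w)\dd X\dd w$. Its image under $g_P$, restricted to the corner, has
density
\be\label{corner}
\int_{X_0(t)}^{h(t)}\KK(X,t-g(X))\dd X,\qquad
X_0(t)=h\big((1-\eps)\tau(t)\big),
\ee
where $\tau(t)$ is the solution on the face $\Theta_c=1-\eps$. By Step~1, $X_0$
is analytic on $\DD_{r+\eps/400}$. By Lemma~\ref{rouche},
$|t-(1-\eps)\tau(t)|\le C\eps$ with $C$ absolute. For $t\in\DD_r$ we may
therefore integrate along the image under $h$ of the segment
$[(1-\eps)\tau(t),t]$. This continues \eqref{corner} to $\DD_r$.

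Now let $|t_1|=r$. Take a disc $N\subset U'$ centred at $h(t_1)$, of radius
independent of $t_1$, on which $g$ varies by less than $w_0/2$. Since $h$ is
uniformly continuous, we can choose $\eps$ so small that the path of
integration lies in $N$ for $t$ near $t_1$. Replace it by the straight segment
and put $t=g(x)$. Then \eqref{corner} becomes an analytic function of $x$ in a
fixed neighbourhood of $h(t_1)$.

Throughout, $|x_e|$ is at most $C$ times the proportion attached to $e$. There
are at most $2^m$ possible sets $c$, and we apply Lemma~\ref{Psi} for each of
them. The total contribution of the corners to $b_{m,j}$ is then at most
$C^m/j!$, on compact subsets of $\DD_r$ and on each of these neighbourhoods.

\emph{Step 3: the sum over $m$.} Near $t_*$, $x=h(t)$ is a local coordinate
equivalent to $\sqrt{t_*-t}$, and $\partial_t=g'(x)^{-1}\partial_x$. By
\eqref{BL}, $\Bo\L_m$ is meromorphic in $x$ at $x_*$. Away from $x_*$ and
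$\bar x_*$, Cauchy's estimates bound it locally by $C^m$. Lemma~\ref{small} and
the two constants theorem improve this to $C^mm^{-\delta m}$. So
$\sum_m\Bo\L_m$ is analytic on $\bar\DD_r\setminus\{t_*,\bar t_*\}$, and it
converges uniformly on a small circle about $x_*$ in the $x$-plane. It remains
to show that each term has at most a simple pole at $x_*$, and to add the
residues.

\emph{Step 4: the poles.} Fix $P$ and a corner $c$. Near $t_*$, replacing
$X_0(t)$ by $x_*$ in \eqref{corner} adds a function analytic in $t$. Integrate
out the proportions and expand each $(\partial_t)_j$ in powers of $\partial_t$.
The contribution to \eqref{BL} is then $\nu(P)$ times
\[
\sum_{l=1}^m\partial_t^{l-1}\int_{x_*}^{h(t)}\KK_l(X,t-g(X))\dd X,
\]
with $\KK_l$ analytic on $U'\times\DD_{w_0}$. Up to an analytic function of
$h(t)$, this is
\[
\sum_{i\ge1}\partial_t^{i-1}\big[h'(t)z_i(h(t))\big],\qquad
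z_i(X)=\sum_{l>i}\partial_w^{l-1-i}\KK_l(X,0).
\]
The $z_i$ are analytic in $X$ and $\z$, so we may compute them for real $\z$
and small $X>0$. By Watson's lemma, $z_i(X)$ is the coefficient of $d^i$ in the
large $d$ expansion of
\[
Z:=e^{dg(X)}\int e^{-(d-\z)\ell}\,\partial_1\cdots\partial_mF_P^d.
\]
Here we integrate over the slice $X_c=X$, with each $x_e$, $e\notin c$,
restricted to a small fixed interval $[0,\eps']$.

Let $k=|c|$. Removing the edges of $c$ leaves $k$ bridgeless components, which
these edges join in a ring. Let $\hat D(q)=d^{-1}\sum_i\cos q_i$. Fourier
transformation on $\ZZ^d$ gives
\[
Z=\frac{e^{\z X}X^{k-1}}{(k-1)!\,I_0(X)^d}\int_{[-\pi,\pi]^d}
(d\hat D)^ke^{Xd\hat D}\prod_{i=1}^k\hat Y_i\,\frac{\dd q}{(2\pi)^d}.
\]
Here $Y_i\ge0$ is the weight of the $i$th component as a function of the
displacement across it. Thus $|Z|\le Cd^k\prod_i\hat Y_i(0)$, with $C$ now
depending on $P$.

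A component with $m_i$ edges is traced by at least $m_i$ steps, and each axis
that is used is used at least twice. Laplace's method, as in
Section~\ref{sec:exp}, gives $\hat Y_i(0)=\O(d^{-\lceil m_i/2\rceil})$. A loop
edge contributes a factor $1/(2d)+\O(d^{-2})$.

A component with no edges is a vertex of degree two, so it is the block
$\{0,m\}$. If there is no such component, then $Z=\O(1)$. If there is one, all
other vertices have degree at least four. Another component then has at least
three edges, or is a single vertex carrying loops. Its weight is $\O(d^{-2})$
unless it is a single loop. Hence $Z=\O(1)$, except when
\[
m=2k-1,\qquad P=\big\{\{0,m\},\{1,2\},\dots,\{m-2,m-1\}\big\},
\]
and $c$ is the set of edges that are not loops. In that case $\nu(P)=(-1)^k$.
Since $\int(d\hat D)^ke^{Xd\hat D}\dd q/(2\pi)^d=\partial_X^kI_0(X)^d$,
\[
Z=d\,e^{\z X}p_1(X)^k\frac{(X/2)^{k-1}}{(k-1)!}+\O(1).
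\]
So $z_i=0$ for $i\ge2$ in every case, and the poles are simple. The term $k=1$
agrees with \eqref{m1}. As $p_1(x_*)=1$, the sum of $\nu(P)z_1(x_*)$ over all
$P$ and $c$ is $-e^{\z x_*}e^{-x_*/2}$.
\end{proof}

\section{Proof of Theorem~\ref{borel}\label{sec:sum}}
We first discard the long walks in \eqref{critical}. Let $G$ now denote the
self-avoiding walk two-point function at $\b<\bc$, and let $H=G-\delta_0$. We
quote two standard facts \cite[Chapters 4 and 5]{Slade}. First, for large $d$
and an absolute constant $C$,
\be\label{IR}
|\hat G(q)|\le C/(1-\hat D(q)),\qquad\|H\|_\oo\le\|H*G\|_\oo\le C/d.
\ee
Second, $|\pi_n|\le\sum_N\pi_n^{(N)}$, where for $N\ge2$ the walks counted by
$\pi^{(N)}$ consist of $2N-1$ self-avoiding lines. Weight each line by a
non-negative function of its length, and let $f_e$ be the weighted two-point
function of line $e$. Then the weighted sum is at most
\be\label{diagram}
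\|f_1\|_\oo\prod_{i=1}^{N-1}\|f_{2i}*f_{2i+1}\|_\oo.
\ee
Line $1$ and at least one line of each pair have positive length. For $N=1$
there is one line and one additional step.

\begin{lem}\label{tail}
For large $d$ and integers $0\le p\le d/5$, we have
$\sum_n\binom np|\lambda_n|\bc^n\le2C^p$.
\end{lem}
\begin{proof}
The arithmetic--geometric mean inequality and Jensen's inequality give, for
$k\le d/4$,
\[
\int\frac{\dd q}{(2\pi)^d(1-\hat D)^k}
\le\Big(\EE(1-\cos q_1)^{-k/d}\Big)^d
\le\Big(\EE(1-\cos q_1)^{-1/4}\Big)^{4k}.
\]
So $\|G^{*k}\|_\oo\le C^k$ by \eqref{IR}.

Distribute the weight $\binom np$ over the lines, as
$\sum\prod_e\binom{n_e}{k_e}$ with $\sum k_e=p$. There are at most $2^{p+2N}$
terms. Cutting a line into $k_e+1$ self-avoiding pieces shows that
$f_e\le G^{*(k_e+1)}$. At most $p$ factors in \eqref{diagram} carry a weight,
and their product is at most $C^p$. Each other factor is at most $C/d$. Summing
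over $N$ and letting $\b\uparrow\bc$, we find that
$\sum_n\binom np|\pi_n|\bc^n$ is at most $C^p$ for $p\ge1$, and at most $1/2$
for $p=0$.

Finally, $\sum|\lambda_n|\bc^n(1+u)^n$ is dominated coefficientwise in $u$ by
$1/(1-\sum|\pi_n|\bc^n(1+u)^n)$.
\end{proof}

Fix $T$. For a formal series $f$ whose Borel transform is analytic near
$[0,T]$, let
\[
Sf=f_0+\int_0^Te^{-dt}(\Bo f)'(t)\dd t
=d\int_0^Te^{-dt}\Bo f(t)\dd t+e^{-dT}\Bo f(T).
\]

\begin{lem}\label{compare}
As $d\to\oo$, $\ \sum_n\lambda_n\bc^n=S\L(\zc)+\O(e^{-dT+o(d)})$.
\end{lem}
\begin{proof}
Take $\z=\zc$. Lemma~\ref{tail} with $p=\lfloor d/5\rfloor$ bounds the sum of
$|\lambda_n|\bc^n$ over $n>Ld/2$ by $2(C/L)^p$. For $n\le Ld/2$ we have
$1-\chi_n\le e^{-Ld/10}$. So we can fix $L$, with $g(L)>T$, such that
\[
\sum_n\lambda_n\bc^n=1+\sum_m\L_m^L+\O(e^{-dT}).
\]

Let $m_0=d/\sqrt{\log d}$. Use \eqref{count} and $\chi_n\le(Ld)^n/n!$, treating
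$n\le d^{3/2}$ and $n>d^{3/2}$ separately. This gives
\[
\sum_{m>m_0}|\L_m^L|\le e^{Cd}d^{-m_0/8}+e^{-d^{3/2}},
\]
which is smaller than every exponential in $d$. By Lemma~\ref{axis}, so is
$\sum_{m>m_0}|S\L_m|$.

For $m\le m_0$, the region $g_P\le T$ contributes
$\sum_j(d)_j\int_0^Te^{-dt}b_{m,j}\dd t$ to \eqref{cutoff}. By \eqref{BL} and
repeated integration by parts, this equals $S\L_m$ plus boundary terms at $T$.
Lemma~\ref{axis} and Cauchy's estimates bound the boundary terms by
\[
e^{-dT}C^m\sum_{j\le m}(Cd)^j/j!.
\]
By Lemma~\ref{Psi}, the region $g_P>T$ obeys the same bound. Since $m_0=o(d)$,
the sum of these bounds over $m\le m_0$ is $e^{-dT+o(d)}$.
\end{proof}

By \eqref{Lambda}, the formal version of \eqref{critical} is
$\z=\frac12+d^{-1}\Phi(\z)$. Lagrange inversion gives its solution and the
corresponding series for $\b$:
\be\label{lagrange}
\z_*=\frac12+\sum_{k\ge1}\frac{d^{-k}}k\,[\eta^{k-1}]\,
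\Phi(\tfrac12+\eta)^k,\qquad
\b_*=\frac1{2d}\sum_{k\ge0}d^{-k}\z_*^k.
\ee
We sum these in the usual convolution algebra of Borel summation \cite{MS}.
Take $\Omega$ from Lemma~\ref{axis}, shrunk slightly, and let
$T'=\sup_\Omega|t|$. The series with $\Bo f$ analytic on $\Omega$ and
\[
\|f\|=|f_0|+T'\sup_\Omega|(\Bo f)'|<\oo
\]
form a Banach algebra, in which $\|d^{-k}\|=T'^k/(k-1)!$. By Lemma~\ref{axis},
$\Phi$ is an entire function of $\z$ with values in this algebra. Cauchy's
estimate gives $\|[\eta^{k-1}]\Phi(\frac12+\eta)^k\|\le C^k$. So both sums in
\eqref{lagrange} converge in norm, and $\Bo\b_*$ is analytic on $\Omega$.

The map $S$ is almost multiplicative:
\[
|Sf|\le\|f\|,\qquad|S(f_1f_2)-Sf_1\,Sf_2|\le e^{-dT}\|f_1\|\|f_2\|.
\]
Apply this to the Taylor series of $\Phi$. It shows that $S\z_*$ solves
\[
\z=\tfrac12+d^{-1}(S\Phi)(\z)+\O(e^{-dT+o(d)}).
\]
By \eqref{critical} and Lemma~\ref{compare}, so does $\zc$. Both numbers are
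bounded, and $S\Phi$ is Lipschitz on bounded sets uniformly in $d$. Hence they
differ by $\O(e^{-dT+o(d)})$. Applying $S$ to $(1-\z_*/d)\b_*=1/(2d)$, we
obtain
\[
\bc=S\b_*+\O(e^{-dT+o(d)}).
\]
By Watson's lemma, $\b_*$ is the asymptotic series of $\bc$, so
$B(t)=\Bo\b_*(2t)$. As $T$ is arbitrary, $B$ is analytic near $[0,\oo)$. Use
the last display with $2T+1$ in place of $T$ to get the bound in
Theorem~\ref{borel} for large $d$. The remaining values of $d$ are absorbed
into $C_T$.\qed

\section{Proofs of Theorems~\ref{bound} and~\ref{order}\label{sec:proof}}
\begin{proof}[Proof of Theorem~\ref{order}]
Singularity analysis \cite[Chapter VI]{FS} and Lemma~\ref{h} give
\[
a_n=n^{-3/2}r^{-n}\big(2A\cos(n\psi+\psi_0)+\O(1/n)\big),\qquad A>0.
\]
So it is enough to prove the second assertion. In the same way,
Lemma~\ref{disc} gives
\be\label{coeffs}
\begin{aligned}
[d^{-n}]\L(\z)&=\O(n!\,n^{-1/2}r^{-n}),\\
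[d^{-n}]\L(\tfrac12)&=-(n+1)!\,a_{n+1}+\O(n!\,n^{-3/2}r^{-n}).
\end{aligned}
\ee

As in Bender's work on rapidly growing series \cite{Bender}, only the linear
terms in \eqref{lagrange} matter. Let $\gamma_n=\Gamma(n+\frac52)r^{-n}$. Then
\[
\sum_{i=0}^n\gamma_i\gamma_{n-i}\le C\gamma_n,\qquad
\sum_{k=2}^nK^k\gamma_{n-k}=\O(\gamma_{n-2})\quad\text{for each fixed }K,
\]
and the same holds for the shifted sequence $\gamma_{n-1}$. By \eqref{coeffs},
$[d^{-n}]\Phi(\z)=\O(\gamma_n)$. So the coefficient of $d^{-n}$ in
$[\eta^{k-1}]\Phi(\frac12+\eta)^k$ is at most $C^k\gamma_n$ in absolute value,
and
\[
[d^{-n}]\z_*=-[d^{-n-1}]\L(\tfrac12)+\O(\gamma_{n-2})=\O(\gamma_{n-1}).
\]
It follows that $|[d^{-n}]\z_*^k|\le C^k\gamma_{n-1}$. The second formula in
\eqref{lagrange} now gives
\[
2[d^{-n}]\b_*=[d^{-n+2}]\z_*+\O(\gamma_{n-4})
=n!\,a_n+\O(n!\,n^{-5/2}r^{-n}).
\]
Finally, $\a_n=2^n[d^{-n}]\b_*$.
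\end{proof}

\begin{proof}[Proof of Theorem~\ref{bound}]
Let $P_M(t)=\sum_{n<M}\a_nt^n/n!$ and $B_M=B-P_M$. We claim that
\be\label{remainder}
|B_M(t)|\le CM^{-3/2}(t/R)^M,\qquad0\le t\le2R.
\ee
This is clear for $M\le2$, so let $M\ge3$. Put $\xi=t/R$. By
Theorem~\ref{order}, the coefficient of $\xi^n$ in $B''$ has the form
$A'n^{1/2}\cos(n\psi+\psi')+\O((n+1)^{-1/2})$. Also $|1-\xi e^{i\psi}|$ is
bounded away from zero for $\xi\ge0$, so the oscillating terms can be summed by
parts.

If $\xi\le1-1/M$, sum the tail of the series in this way. We get
\[
|B_M''(t)|\le C\xi^{M-2}\Big(M^{1/2}+\frac{M^{-1/2}}{1-\xi}\Big)
\le CM^{1/2}\xi^{M-2}.
\]
If $1-1/M\le\xi\le2$, then $\xi^{M-2}$ is bounded away from zero, and $B''$ is
bounded by Theorem~\ref{borel}. Summing $P_M''$ by parts, we again get
$|B_M''(t)|\le CM^{1/2}\xi^{M-2}$. Integrating twice from $0$ proves
\eqref{remainder}.

For $t\ge2R$, Theorem~\ref{order} gives $|P_M(t)|\le CM^{-3/2}(t/R)^M$
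directly. By Theorem~\ref{borel} with $T=2R$,
\[
\bc-\sum_{n<M}\a_ns^n=\frac1s\int_0^{2R}e^{-t/s}B_M\dd t
-\frac1s\int_{2R}^\oo e^{-t/s}P_M\dd t+\O(e^{-2R/s}).
\]
The two integrals together contribute at most $CM!\,M^{-3/2}(s/R)^M$. So does
the last term, because $e^{-2R/s}\le2^{-M}M!\,(s/R)^M$.
\end{proof}

\end{document}
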